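\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\ZZ{{\mathbb Z}}
\newcommand\NN{{\mathbb N}}
\newcommand\HH{{\mathbb H}}
\newcommand\TT{{\mathbb T}}
\newcommand\EE{{\mathbb E}}
\newcommand\one{{\mathbf 1}}
\newcommand\ent{\operatorname{ent}}
\newcommand\df{\textbf}

\title{Finite Contours in the Three-Coloring Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Baxter's three-coloring model on the hexagonal lattice has no infinite contour: under every periodic measure of maximal entropy, all two-colored paths close into finite loops. Equivalently, the fully packed loop $O(2)$ model has no bi-infinite path. The proof uses neither correlation inequalities nor integrability. It combines a count of ends, a surgery on height functions, and a color exchange along part of a contour.

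As a consequence, the three-state Potts antiferromagnet on the kagome lattice has no long-range color order at zero temperature. We also rule out three-sublattice order for uniform four-colorings of the triangular lattice.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

A system with exponentially many ground states may still be ordered at zero temperature, because one pattern can admit more local fluctuations than the others. A standard test case is the set of proper $3$-colorings of the edges of the hexagonal lattice. These are the ground states of the $3$-state Potts antiferromagnet on the kagome lattice. Baxter \cite{Bax} computed their entropy by the Bethe ansatz. Huse and Rutenberg \cite{HR} predicted that a uniformly random coloring narrowly fails to order, so that color correlations decay to zero; see also \cite{KH}.

This prediction has remained unproved. Mixing is known on the kagome lattice for at least $6$ colors \cite{SS}, and for $5$ colors at zero temperature \cite{Jal}. The three-coloring model is also the loop $O(n)$ model with $n=2$ and edge weight $x=\infty$. For $n=2$, infinite paths have been excluded when $1/\sqrt2\le x\le1$ \cite{GM,GL,GHZ}. Those proofs rest on positive association, which is not available for $x>1$. For $n=1$ and $x=\infty$, Glazman and Rey \cite{GR} showed that non-frozen measures have at most one infinite path. Peled and Spinka \cite[Section 2]{PS} point to the absence of rigorous results for $n=2$ and $x=\infty$.

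Without positive association it is hard to exclude a single infinite interface. Finite energy is not enough in the full plane \cite{HM}, although non-coexistence does hold in a half-plane \cite{KK}. Holroyd and Li \cite{HL} found a way around this for a class of constrained percolation models. They first use local surgery and a bound on the number of ends to show that there are finitely many infinite contours. They then show that a finite nonzero number is incompatible with the symmetries of the model. Their theorem assumes finite energy, and assumes that an ergodic measure has the relevant symmetries.

We follow the same two steps, but neither assumption is available to us. The coloring constraint is too rigid for finite energy, and color symmetry is what we wish to prove. Both are obtained here, in the weaker forms that we need, from maximality of the entropy.

\subsection{The Three-Coloring Model}

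Let $e_1,e_2,e_3$ be unit vectors in the plane with sum zero and with $e_1$ horizontal. They generate a triangular lattice $\TT$. Let $\HH$ be the dual hexagonal lattice. We identify the points of $\TT$ with the faces of $\HH$ and call them \df{faces}.

A \df{coloring} gives each edge of $\HH$ one of the colors $A,B,C$, in such a way that all three colors appear at every vertex. Let $\Omega$ be the set of colorings. A probability measure $\mu$ on $\Omega$ is \df{periodic} if it is invariant under a finite-index subgroup of the translation group $\TT$. It then has an entropy per face, $\ent(\mu)$. Let $\mathfrak h$ be the largest possible value. We call $\mu$ \df{maximal} if it is periodic and $\ent(\mu)=\mathfrak h$. These measures are the infinite-volume versions of the uniform distribution; see (F3) below.

\subsection{Contours}

The edges of color $A$ form a perfect matching $M=M(\omega)$ of $\HH$. The other edges form disjoint cycles and bi-infinite paths, along which $B$ and $C$ alternate. We call these components \df{contours}. By symmetry, whatever we prove about them also holds for the other two pairs of colors. Here is our main result.

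\begin{theorem}\label{main}
If $\mu$ is maximal, then $\mu$-a.s.\ every contour is finite.
\end{theorem}

The Gibbs property alone would not suffice. If each edge is colored according to its direction, then no finite modification is possible. The point mass at this coloring is a translation-invariant Gibbs measure, and all its contours are infinite.

\subsection{Applications}

A \df{rectangle} $\Lambda$ is the set of vertices of $\HH$ in an axis-parallel rectangle of the plane. We write $|\Lambda|$ for half the number of these vertices. A coloring of $\Lambda$ colors the set $E(\Lambda)$ of edges incident to $\Lambda$, with all three colors appearing at each vertex of $\Lambda$. Let $Z(\Lambda)$ be the number of such colorings. For an edge $e$, put
\[
X_e=\one\{\omega(e)=B\}-\one\{\omega(e)=C\}.
\]

\begin{theorem}\label{lro}
The three-coloring model has no long-range color order, in the following senses.
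\begin{enumerate}[label=\Roman*.]
\item Every maximal measure $\mu$ is invariant under all permutations of the colors. For each edge $e$ we have $\mu(\omega(e)=\omega(e'))\to\frac13$ as $e'\to\infty$.
\item Let $\omega$ be a uniformly random coloring of $\Lambda_n$, where $\Lambda_n$ are rectangles whose side lengths tend to infinity. Then
\[
\sup_{w:E(\Lambda_n)\to[-1,1]}\ \EE\Big[\Big(\frac1{|\Lambda_n|}\sum_e w(e)X_e\Big)^2\Big]\longrightarrow0 .
\]
\end{enumerate}
\end{theorem}

Part II says that every staggered magnetization vanishes, including that of the $\sqrt3\times\sqrt3$ pattern.

Next consider proper colorings of the vertices of $\TT$ with four colors, the elements of $\ZZ_2^2$. Adding the colors on the two sides of each edge of $\HH$ gives a $4$-to-$1$ map onto $\Omega$.

\begin{theorem}\label{four}
Let $\nu$ be a measure of maximal entropy on proper $4$-colorings of $\TT$, invariant and ergodic under a finite-index group of translations. Then there are three colors such that $\nu$ is invariant under all their permutations.
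\end{theorem}

This excludes any state in which the three sublattices of $\TT$ prefer three different colors.

Our results are qualitative. We do not obtain the predicted power law, nor uniqueness of the maximal measure. We also do not exclude a state of the four-coloring model in which one color is distinguished, so delocalization of the height function remains open.

Section \ref{s2} collects facts about heights and entropy. In Section \ref{s3} we exclude infinitely many infinite contours, and in Section \ref{s4} we exclude a finite nonzero number, which proves Theorem \ref{main}. Theorems \ref{lro} and \ref{four} are proved in Section \ref{s5}. The combinatorial lemma used in Section \ref{s3} is proved in Appendix \ref{app}.

\section{Contours and Heights}\label{s2}

We use four standard facts. The first three belong to the theory of shifts of finite type; see \cite{LR,Rue,BS}.

\begin{enumerate}[label=(F\arabic*)]
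\item Translates and averages of maximal measures are maximal. So is almost every ergodic component of a translation-invariant maximal measure. If $\mu$ is translation-invariant, the Shannon entropy of its marginal on a rectangle $\Lambda$ is at least $\ent(\mu)|\Lambda|$ minus a constant times the perimeter.
\item (Lanford--Ruelle.) Under a maximal measure, given the colors outside a finite set of edges, all admissible completions are equally likely.
\item If the side lengths of the rectangles $\Lambda_n$ tend to infinity, then $|\Lambda_n|^{-1}\log Z(\Lambda_n)\to\mathfrak h$. A uniform coloring of $\Lambda_n$, seen from a uniformly chosen face, has only translation-invariant maximal measures as local limit points.
\item In a translation-invariant bond percolation on $\TT$, a.s.\ no cluster has three or more ends \cite{BK,BLPS}. No finite energy is needed for this.
\end{enumerate}

From now on, ``ergodic'' means invariant and ergodic under all of $\TT$. By (F1), it suffices to prove Theorem \ref{main} for ergodic maximal measures.

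We recall the height function of a perfect matching \cite{Thu}. For $u\in\ZZ^3$ put $\pi(u)=\sum_i u_ie_i$ and $|u|=u_1+u_2+u_3$. A \df{height function} is a map $h:\TT\to\ZZ$ such that
\[
h(f+e_i)-h(f)\in\{1,-2\},\qquad h(\pi(u))\equiv|u|\pmod 3
\]
for all $f,i,u$. The edges of $\HH$ across which the increment is $-2$ form a perfect matching. Each perfect matching arises in this way from a unique $h$ with $h(0)=0$. The minimum of two height functions is a height function.

Join two adjacent faces if their common edge is in the matching. The resulting components are the \df{clusters} of the matching, or of $h$. The parity of $h$ is constant on each cluster. For the matching $M(\omega)$, clusters do not cross contours, and the faces along one side of a contour lie in a single cluster.

A coloring has three height functions $h_A,h_B,h_C$, one for each color class, normalized to vanish at $0$. Their sum is zero. Put
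\[
g=(h_B-h_C)/3.
\]
Then $g(f+e_i)-g(f)$ equals $0$, $-1$ or $1$ according as the edge crossed has color $A$, $B$ or $C$.

The lattice $\HH$ is bipartite, with black and white vertices. Direct each $B$-edge from black to white and each $C$-edge from white to black. The two possible colorings of a contour then become its two orientations, and $g$ counts signed crossings of contours. Hence
\begin{equation}\label{gsum}
g(f')-g(f)=\sum_{\gamma\text{ separates }f\text{ from }f'}\pm1,
\end{equation}
where the sum is over contours $\gamma$. The sign attached to $\gamma$ changes when $B$ and $C$ are exchanged on $\gamma$. The number of terms is at most the graph distance from $f$ to $f'$.

Under an ergodic measure, the ergodic theorem gives a deterministic linear function $s_A$ such that $h_A(nf)/n\to s_A(f)$ a.s.\ for every $f\in\TT$. We call $s_A$ the \df{slope} of $A$, and define $s_B,s_C$ in the same way. The three slopes sum to zero. Since $h_A$ is Lipschitz, $s_A=0$ implies that $h_A(f)=o(\|f\|)$ a.s.

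For $\theta\in[0,1]$, let $\mu^\theta$ be obtained from $\mu$ by exchanging $B$ and $C$ on each contour, independently with probability $\theta$.

\begin{lemma}\label{swap}
Let $\mu$ be maximal.
\begin{enumerate}[label=\Roman*.]
\item Given $M$ and the orientations of the infinite contours, the finite contours are oriented independently and uniformly.
\item If $\mu$ is ergodic, then almost every ergodic component of $\mu^\theta$ is maximal, with slopes
\[
s_A,\qquad (1-\theta)s_B+\theta s_C,\qquad \theta s_B+(1-\theta)s_C .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By (F2), reversing a specified finite cycle, on the event that it is a contour, preserves $\mu$. This gives I.

The measure $\mu^\theta$ also has the property in I, and it has the same law of $M$. For either measure, the entropy in a rectangle is the entropy of $M$ there, plus $\log2$ times the expected number of contours inside the rectangle, up to an error of the order of the perimeter. So $\mu^\theta$ is maximal, and so are its components.

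Let $g'$ be the function $g$ after the exchanges. By \eqref{gsum}, given the original coloring, $g'(ne_i)$ has mean $(1-2\theta)g(ne_i)$ and variance at most $n$. Hence $s_B-s_C$ is a.s.\ multiplied by $1-2\theta$, while $s_A$ is unchanged.
\end{proof}

A \df{finite modification} of a perfect matching is a perfect matching that differs from it on finitely many edges. The next lemma takes the place of finite energy.

\begin{lemma}\label{mod}
Let $\mu$ be ergodic and maximal. Then $\mu$-a.s.\ no finite modification of $M$ has a cluster with three or more ends.
\end{lemma}

\begin{proof}
We may work under $\mu^{1/2}$, which is maximal and has the same law of $M$. There are countably many finite modifications of a coloring. So, by (F2) and (F4), a.s.\ no finite modification $\omega'$ of $\omega$ is such that $M(\omega')$ has a cluster with three or more ends.

Let $M'$ be a finite modification of $M$. Choose height functions $h,h'$ for $M,M'$ that agree outside a finite set. Only finitely many contours of $M$ meet the symmetric difference of $M$ and $M'$. Given $M$, with positive probability each of them is oriented so that the faces on its left have even $h$. On this event, orient the contours of $M'$ that meet the symmetric difference by the same rule, using $h'$. All other contours are common to $M$ and $M'$, and we leave them as they are. The result is a finite modification $\omega'$ of $\omega$ with $M(\omega')=M'$. The lemma follows.
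\end{proof}

\section{Non-existence of Infinitely Many Infinite Contours}\label{s3}

Local changes of a matching were used in place of finite energy in \cite{GR}. We need a change that merges many infinite clusters at once.

Given a height function $h$ and an integer $\kappa\ge1$, call a face $z$ \df{$\kappa$-good} if
\[
|h(f)-h(z)|\le\kappa+\|f-z\|/6\qquad\text{for all }f\in\TT.
\]

\begin{lemma}\label{pit}
For each $\kappa$ there is $K$ such that the following holds for all sufficiently large $L$. Let $h$ be a height function, let $p\in\ZZ^3$, and let $\ell_1,\ell_2,\ell_3\in[0.9L,1.1L]$ be integers. Suppose that for each $j$ the face $z_j=\pi(p)+\ell_je_j$ is $\kappa$-good and $h(z_j)=|p|+\ell_j$. Fix a parity. Then there are a height function $h'$ and a finite set $D\subset\TT$ such that:
\begin{enumerate}[label=\Roman*.]
\item $h'=h$ outside $D$;
\item $D$ contains every face within distance $L/20$ of $\pi(p)$;
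\item the faces outside $D$ that are adjacent to $D$, and at which $h$ has the given parity, lie in at most $K$ clusters of $h'$.
\end{enumerate}
\end{lemma}

The proof is an explicit construction, given in Appendix \ref{app}. What matters is that $K$ does not depend on $L$.

\begin{lemma}\label{flat}
If $\mu$ is ergodic and maximal with $s_A=0$, then a.s.\ there are finitely many infinite contours.
\end{lemma}

\begin{proof}
Suppose not. By ergodicity there are then infinitely many a.s. Any $k$ of them cut the plane into $k+1$ regions, each containing an infinite cluster. So there are infinitely many infinite clusters.

Write $h=h_A$, and let $\varepsilon>0$ be a small absolute constant. Since $h(f)=o(\|f\|)$ a.s., we can choose $\kappa$ so that a given face fails to be $\kappa$-good with probability less than $\varepsilon$. Let $K$ be given by Lemma \ref{pit}. Almost surely, the following hold for all large $L$:
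\begin{itemize}
\item $|h|\le L/100$ on the ball of radius $2L$ about $0$;
\item at most a fraction $\varepsilon$ of the faces in this ball fail to be $\kappa$-good;
\item the ball of radius $L/40$ about $0$ meets at least $4K+1$ infinite clusters.
\end{itemize}

Consider the points $p\in\ZZ^3$ with $\|\pi(p)\|\le L/40$ and $-1.05L\le|p|\le-0.95L$. There are at least $cL^3$ of them, for an absolute constant $c>0$. For each such $p$ and each $j$, the sequence
\[
t\mapsto h(\pi(p)+te_j)-|p|-t
\]
takes values in $3\ZZ$ and has increments $0$ or $-3$. It is positive at $t=0$ and negative at $t=\lfloor1.1L\rfloor$. Let $\ell_j$ be its first zero. Then $\ell_j\in[0.9L,1.1L]$.

The face $z_j=\pi(p)+\ell_je_j$ and the number $\ell_j$ together determine $p$. So, for each $j$, a face occurs as $z_j$ for at most $2L$ points $p$. Hence only $O(\varepsilon L^3)$ points $p$ have some $z_j$ that is not $\kappa$-good. If $\varepsilon$ is small enough, some $p$ therefore satisfies the hypotheses of Lemma \ref{pit}.

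At least $2K+1$ of the infinite clusters that meet the ball of radius $L/40$ have the same parity. Apply the lemma with this parity. Each of these clusters meets $D$, by II. After $D$ is removed, each of them therefore has an infinite component containing a face adjacent to $D$. By I, these are $2K+1$ distinct infinite components for $h'$ as well, once $D$ is removed. By III, three of them belong to one cluster of $h'$. That cluster has at least three ends, contradicting Lemma \ref{mod}.
\end{proof}

\begin{proposition}\label{finite}
If $\mu$ is ergodic and maximal, then $s_A=s_B=s_C=0$, and a.s.\ there are finitely many infinite contours.
\end{proposition}

\begin{proof}
By Lemma \ref{flat}, it suffices to show that the slopes vanish. Suppose not. After permuting colors, we may assume that $s_C=-2u$ with $u\ne0$.

Lemma \ref{swap} applies to any pair of colors. Use it for the pair $A,B$ with $\theta=\frac12$. This gives an ergodic maximal measure with slopes $(u,u,-2u)$. Use it again for the pair $A,C$ with $\theta=\frac13$. This gives an ergodic maximal measure $\mu'$ with slopes $(0,u,-u)$.

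By Lemma \ref{flat}, the number of infinite contours under $\mu'$ is a finite constant $N$. The finite contours contribute mean zero to \eqref{gsum}, by Lemma \ref{swap} I. Thus $|\EE_{\mu'} g(f)|\le N$ for all $f$. But $\EE_{\mu'} g(nf)/n\to\frac23u(f)$, which is a contradiction.
\end{proof}

\section{Non-existence of Finitely Many Infinite Contours}\label{s4}

In this section we prove Theorem \ref{main}. Let $\mu$ be ergodic and maximal. By Proposition \ref{finite}, the number of infinite contours is a.s.\ a finite constant $N$. We assume that $N\ge1$ and derive a contradiction.

We will exchange $B$ and $C$ on a finite piece of an infinite contour. This breaks the coloring rule only at the two ends of the piece. We show that such defects can be allowed without increasing the partition function, although an infinite contour offers many ways to create them.

The argument is a combinatorial relative of the uncertainty inequalities used for quantum chains by Pitaevskii and Stringari \cite{PiS} and Shastry \cite{Sha}. Lemma \ref{rigid} is a form of rigidity in the sense of \cite{AGL,GP}. A different Mermin--Wagner argument, for the double-dimer model and its relatives, appears in \cite{TW}.

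For $r\in\ZZ$, \df{row} $r$ is the set of vertical edges of $\HH$ whose midpoints lie on the horizontal line at height $r\sqrt3/2$. Reflection in this line preserves $\HH$. Let $(x_j)_{j\in\ZZ}$ be the edges of row $0$ in order, and write $x=x_0$. We write $e\leftrightarrow e'$ if the two edges lie on a common contour.

\begin{lemma}\label{conn}
There is $\alpha\in(0,1)$ such that $\mu(x\leftrightarrow x_j)>\alpha$ for infinitely many $j>0$.
\end{lemma}

\begin{proof}
Let $\rho$ be the probability that $x$ lies on an infinite contour. If $\rho=0$, then every infinite contour is a horizontal zigzag. By invariance under vertical translations, their number is then $0$ or $\infty$. So $\rho>0$.

Let $S_n$ be the number of edges among $x_1,\dots,x_n$ that lie on infinite contours. Two applications of the Cauchy--Schwarz inequality give
\[
\sum_{i,j=1}^n\mu(x_i\leftrightarrow x_j)\ge\frac{\EE S_n^2}{N}\ge\frac{\rho^2n^2}{N}.
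\]
By translation invariance we may take $\alpha=\rho^2/(2N)$.
\end{proof}

\begin{lemma}\label{rigid}
The color of $x$ is a.s.\ determined by the colors of the other edges of row $0$.
\end{lemma}

\begin{proof}
Let $F$ be the set of faces that are not surrounded by any finite contour. It contains the faces along an infinite contour, so it is nonempty. By \eqref{gsum}, any two values of $g$ on $F$ differ by at most $N$. Hence $G=g-\min_Fg$ is a well-defined stationary field with values in $\ZZ$.

By the ergodic theorem for the shift by $e_1$, the empirical distributions of $(G(je_1))_{j>0}$ and $(G(je_1))_{j<0}$ converge a.s.\ to the same, possibly random, probability measure on $\ZZ$.

The colors of the edges $x_j$, $j\ne0$, determine $G$ up to an additive constant on each of the two half-lines of faces separated by $x$. A probability measure on $\ZZ$ differs from all its nontrivial translates. So exactly one value of the increment across $x$ makes the two limiting distributions agree. That increment determines the color of $x$.
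\end{proof}

Put $\delta=\alpha/4$. By Lemma \ref{rigid}, there are a finite set $I$ of edges of row $0$, with $x\notin I$, and a function $\psi$ of their colors, such that
\[
\mu\big(\omega(x)\ne\psi(\omega|_I)\big)\le\delta^2.
\]
By Lemma \ref{conn}, we can choose an edge $y\notin I\cup\{x\}$ of row $0$ with $\mu(x\leftrightarrow y)>\alpha$.

For an integer $R$, let $Q=(-R,R)\times(-R\sqrt3,R\sqrt3)$. Let $\mathcal G$ be the event that $x$ and $y$ both belong to a path of edges not colored $A$ that is contained in $Q$. Fix $R$ so large that $Q$ contains $I$, $x$ and $y$, and $\mu(\mathcal G)\ge\alpha$.

Let $\Xi$ be the set of all assignments of colors to the edges of row $0$ in $Q$. For $\xi\in\Xi$, put
\[
d(\xi)=\begin{cases}\delta&\text{if }\xi(x)=\psi(\xi|_I),\\ 1/\delta&\text{otherwise.}\end{cases}
\]
We also regard $d$ as a function of $\omega$. Then $\EE_\mu d\le2\delta=\alpha/2$. So we can fix $t\in(0,\delta/2]$ small enough that
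\begin{equation}\label{gain}
\gamma:=\EE_\mu\log\big(1-td+t\one_{\mathcal G}\big)>0.
\end{equation}

If $\xi(x),\xi(y)\in\{B,C\}$, let $\bar\xi$ be obtained from $\xi$ by exchanging $B$ and $C$ at both $x$ and $y$. Define a symmetric matrix $k$ on $\Xi$ by
\[
k(\xi,\xi)=1-td(\xi),\qquad k(\xi,\bar\xi)=t,
\]
with all other entries zero. Its entries are nonnegative.

\begin{lemma}\label{norm}
The operator norm of $k$ on $\ell^2(\Xi)$ is at most $1$.
\end{lemma}

\begin{proof}
The matrix is block diagonal. Its $1\times1$ blocks lie in $[\frac12,1]$. Each remaining block is $\mathrm{Id}-tP$, where
\[
P=\begin{pmatrix}d(\xi)&-1\\-1&d(\bar\xi)\end{pmatrix}.
\]
The assignments $\xi$ and $\bar\xi$ agree on $I$ and differ at $x$. So at least one of $d(\xi),d(\bar\xi)$ equals $1/\delta$, and their product is at least $1$. Hence $P$ is positive semidefinite. Its trace is at most $2/\delta$, so the eigenvalues of $\mathrm{Id}-tP$ lie in $[0,1]$.
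\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Tile a rectangle with an $n\times n$ array of translates of $Q$, called \df{cells}. Let $\Lambda$ be the set of vertices in the closed rectangle. Its top and bottom sides, and the middle line of each cell, lie on even rows. Call the $n$ rows through the middles of the cells \df{marked}.

Split each edge of a marked row into an upper and a lower half. A \df{generalized coloring} of $\Lambda$ may give the two halves different colors, but must still show all three colors at each vertex of $\Lambda$. Its weight is the product over all cells of $k(\xi^-,\xi^+)$, where $\xi^-$ and $\xi^+$ are the colors of the lower and upper halves in the middle row of the cell. Let $\widetilde Z$ be the total weight. We bound it from both sides.

\emph{Upper bound.} Let $T(\xi,\xi')$ be the number of colorings of the layer of $\Lambda$ between an even row and the next row, given their colors $\xi$ and $\xi'$. By reflection, the following layer has the transposed matrix. So $S=TT^{\mathsf T}$ is a symmetric matrix with nonnegative entries. If $\Lambda$ has $2m$ layers, then
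\[
\|S\|^m=\|S^m\|\le\langle\one,S^m\one\rangle=Z(\Lambda),
\]
because the norm of a nonnegative matrix is at most the sum of its entries.

The quantity $\widetilde Z$ is obtained from $\langle\one,S^m\one\rangle$ by inserting the tensor power $k^{\otimes n}$ at each marked row. This operator has norm at most $1$, by Lemma \ref{norm}. A row has $2Rn$ edges, so $\|\one\|^2=3^{2Rn}$. Therefore $\widetilde Z\le3^{2Rn}Z(\Lambda)$, and (F3) gives
\begin{equation}\label{upper}
\log\widetilde Z\le\mathfrak h|\Lambda|+o(n^2).
\end{equation}

\emph{Lower bound.} Let $\omega$ be an ordinary coloring of $\Lambda$. For a cell $q$, let $d_q$, $\mathcal G_q$, $x_q$ and $y_q$ be the corresponding translates of $d$, $\mathcal G$, $x$ and $y$. If $\mathcal G_q$ occurs, choose a path in $q$ from the midpoint of $x_q$ to the midpoint of $y_q$ that avoids the color $A$. Make the choice by a rule that depends only on the $A$-edges.

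Take any set $J$ of cells in which $\mathcal G_q$ occurs, and exchange $B$ and $C$ along the chosen paths in these cells. The paths are disjoint, and every vertex still shows all three colors. For $q\in J$, the two halves of the middle row of $q$ now differ exactly at $x_q$ and $y_q$. The other cells are unchanged. So we obtain a generalized coloring of weight
\[
t^{|J|}\prod_{q\notin J}\big(1-td_q(\omega)\big).
\]
This generalized coloring determines $J$. It has the same $A$-edges as $\omega$, so it also determines the paths, and hence $\omega$. Summing over $\omega$ and $J$ gives
\[
\widetilde Z\ge\sum_\omega W(\omega),\qquad W(\omega)=\prod_q\big(1-td_q(\omega)+t\one_{\mathcal G_q}(\omega)\big).
\]
Let $\mu_\Lambda$ be the marginal of $\mu$ on $E(\Lambda)$, and let $H(\mu_\Lambda)$ be its Shannon entropy. By Jensen's inequality, (F1) and \eqref{gain},
\[
\log\widetilde Z\ge H(\mu_\Lambda)+\EE_\mu\log W\ge\mathfrak h|\Lambda|-O(n)+\gamma n^2 .
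\]
This contradicts \eqref{upper} for large $n$. Hence $N=0$.
\end{proof}

\section{Order in the Kagome and Triangular Antiferromagnets}\label{s5}

\begin{proof}[Proof of Theorem \ref{lro}]
Part I. By Theorem \ref{main} and Lemma \ref{swap} I, all contours are oriented independently and uniformly given $M$. So $\mu$ is invariant under exchanging $B$ and $C$. The same holds for the other two pairs of colors, so $\mu$ is invariant under every permutation. It follows that
\[
\Big|\mu(\omega(e)=\omega(e'))-\tfrac13\Big|=|\EE X_eX_{e'}|\le\mu(e\leftrightarrow e').
\]
The right side tends to zero, because the contour through $e$ is a.s.\ finite.

Part II. Given the $A$-edges of $\Lambda_n$, the components formed by the other edges are oriented independently and uniformly. Let $p_n(r)$ be the expected fraction of edges that lie in such a component with more than $r$ edges. For every $w$ and $r$,
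\[
\EE\Big[\Big(\sum_e w(e)X_e\Big)^2\Big]\le r\,|E(\Lambda_n)|+p_n(r)\,|E(\Lambda_n)|^2 .
\]
By (F3), every subsequence has a further subsequence along which the coloring converges locally to a translation-invariant maximal measure $\mu$. Along it, $p_n(r)$ converges to the density under $\mu$ of edges in contours of length greater than $r$. By Theorem \ref{main}, this density tends to zero as $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
A finite-to-one factor map preserves entropy. Every periodic measure on $\Omega$ lifts to a periodic measure on $4$-colorings, by choosing the color of one face uniformly. So the image of $\nu$ in $\Omega$ is maximal.

Split the four colors into two pairs. The components of $\TT$ that use one pair are separated from those that use the other pair by the contours of two of the three edge colors. These contours are all finite, by Theorem \ref{main}. So the two pairs cannot both have an infinite component. By ergodicity, one of the pairs a.s.\ has only finite components.

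The Lanford--Ruelle theorem applies to $\nu$ as well. As in Lemma \ref{swap} I, it shows that $\nu$ is invariant under the transposition of that pair.

There are three ways to split the colors, and we obtain one transposition from each. As edges of the complete graph on the four colors, these transpositions form a triangle or a star. In both cases they generate all permutations of some three colors.
\end{proof}

\appendix
\section{Proof of Lemma \ref{pit}}\label{app}

We lower $h$ onto the corner of an octant that has been cut by three planes. On the flat sides of the octant, the clusters are parallel lines running downhill. The planes are chosen so that they join up the lines of the given parity.

Translating in $\ZZ^3$, we may assume that $p=0$. Let $\epsilon_1,\epsilon_2,\epsilon_3$ be the standard basis of $\ZZ^3$. Put $\one=(1,1,1)$ and $s_{ij}=\epsilon_i+\epsilon_j$ for $i\neq j$. Let $\NN=\{0,1,\dots\}$. With indices taken modulo $3$, define
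\[
F_j(u)=u_j+5u_{j+1}+3u_{j+2}.
\]
Note that $F_j(u)\equiv|u|\pmod2$ and $F_j(\one)=9$. Choose $m_j\in\{\ell_j-2\kappa-10,\ \ell_j-2\kappa-11\}$ with the given parity. For large $L$ we have $m_j\in[0.8L,1.1L]$. Set
\[
V=\{u\in\NN^3: F_j(u)\ge m_j\text{ for }j=1,2,3\},\qquad
\partial V=\{u\in V:u-\one\notin V\}.
\]
The construction is symmetric under cyclic permutations of the indices.

Each face $f$ equals $\pi(u)$ for exactly one $u\in\partial V$, and we put $\varphi(f)=|u|$. Since $V$ is closed under adding each $\epsilon_i$, the increments $\varphi(f+e_i)-\varphi(f)$ are at most $1$. They are congruent to $1$ modulo $3$ and sum to zero around each triangle. So $\varphi$ is a height function. Define
\[
h'=\min(h,\varphi),\qquad D=\{f:\varphi(f)<h(f)\},\qquad P=\{u\in\partial V:|u|\le h(\pi(u))\}.
\]
We have $\varphi(f)\ge\|f\|$, and $z_1$ is $\kappa$-good. So $D$ is finite, and I holds.

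Call two points of $P$ \df{linked} if they are joined by a path in $P$ with steps $\pm s_{ij}$. Such a step joins two adjacent faces whose values of $h'$ differ by $2$. So linked points project into the same cluster of $h'$.

\medskip
\noindent\emph{Step 1: the three planes lie below $h$.} We claim that
\begin{equation}\label{below}
u\in\NN^3\text{ and }F_j(u)\le m_j+8\text{ for some }j\quad\Longrightarrow\quad |u|<h(\pi(u)).
\end{equation}
Take $j=1$. Put $a=\ell_1-F_1(u)\ge2\kappa+2$ and $b=u_2+u_3$. Then
\[
\ell_1-|u|=a+4u_2+2u_3\ge a+2b,\qquad
\|\pi(u)-z_1\|\le a+6b\le3(\ell_1-|u|).
\]
Since $z_1$ is $\kappa$-good and $h(z_1)=\ell_1$, it follows that
\[
h(\pi(u))\ge\ell_1-\kappa-\tfrac12(\ell_1-|u|)>|u|.
\]
This proves \eqref{below}.

Now let $\|f\|\le L/20$, and let $u$ be the lowest point of $\NN^3$ with $\pi(u)=f$. One coordinate of $u$ is zero, so $|u|\le2\|f\|$. Hence $F_1(u)\le10\|f\|<m_1$, and $u\notin V$. The point $u'\in\partial V$ above $f$ therefore has $u'-\one\in\NN^3\setminus V$. So $F_j(u')\le m_j+8$ for some $j$, and \eqref{below} gives $f\in D$. This proves II.

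\medskip
\noindent\emph{Step 2: descent along a side of the octant.} Let $f\notin D$ be adjacent to $D$, with $h(f)$ of the given parity. The function $h-\varphi$ takes values in $3\ZZ$ and changes by at most $3$ between neighbors. So $h(f)=\varphi(f)$, and the point $u\in\partial V$ above $f$ lies in $P$. To prove III, it suffices to link $u$ to a point of a set whose size is bounded in terms of $\kappa$.

By \eqref{below}, $F_j(u)\ge m_j+9$ for all $j$. Since $u-\one\notin V$, some coordinate $u_i$ is zero. Let $s=\one-\epsilon_i$. Subtract $s$ from $u$ repeatedly, for as long as the result stays in $V$. Each point visited has $i$th coordinate zero, so it lies in $\partial V$. At each step the coordinate sum drops by $2$, while $h$ drops by at most $2$. So all these points lie in $P$. Let $w$ be the last one.

Suppose first that $w=r\epsilon_j$ lies on an axis. Then $r\ge m_j$, because $w\in V$. Also $r\le\ell_j+6\kappa/5$, because $w\in P$ and $z_j$ is $\kappa$-good. There are $O(\kappa)$ such points.

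Otherwise $w-s\in\NN^3$, so $F_j(w-s)<m_j$ for some $j$. By symmetry we take $j=1$. Define the \df{level} of a point $v$ to be $F_1(v)-m_1$. The level of $w$ is even and nonnegative. The steps $s_{13}$, $s_{12}$ and $s_{23}$ raise the level by $4$, $6$ and $8$ respectively.

The case $i=1$ cannot occur. Indeed, on the plane $u_1=0$ we have $7F_1=2F_2+11F_3$, which would give $F_1(w)\ge1.4L>m_1+8$. Two cases remain:
\begin{enumerate}[label=(\alph*)]
\item $w_2=0$, $w_3\ge1$, and the level of $w$ is $0$ or $2$;
\item $w_3=0$, $w_2\ge1$, and the level of $w$ is $0$, $2$ or $4$.
\end{enumerate}
On each of the planes $u_2=0$ and $u_3=0$, any two of $F_1,F_2,F_3$ are linearly independent. So, apart from an absolutely bounded number of exceptional points $w$, we have
\begin{equation}\label{margin}
F_2(w)\ge m_2+30,\qquad F_3(w)\ge m_3+30 .
\end{equation}

\medskip
\noindent\emph{Step 3: moving along the plane to its tip.} Assume \eqref{margin}. If the level of $w$ is not $0$, we first reach level $0$ in two steps:
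\begin{itemize}
\item in case (a), from level $2$, use $+s_{12},-s_{23}$;
\item in case (b), from level $2$, use $+s_{13},-s_{12}$;
\item in case (b), from level $4$, use $+s_{13},-s_{23}$.
\end{itemize}
From a point $v$ of level $0$, use the following two moves. The last column gives the levels after each step.
\[
\begin{array}{llll}
\text{condition}&\text{steps}&\text{displacement}&\text{levels}\\[2pt]
v_2\ge1 & +s_{13},+s_{13},-s_{23} & (2,-1,1) & 4,8,0\\
v_2=0,\ v_3\ge2\quad & +s_{12},-s_{13},+s_{12},-s_{23}\quad & (1,1,-2)\quad & 6,2,8,0
\end{array}
\]
Each move increases $v_1$, so the process stops. It stops at a point with $v_2=0$, $v_3\le1$ and $F_1(v)=m_1$. There are two such points.

It remains to check that the path stays in $P$. Every point visited lies in $\NN^3$ and has level between $0$ and $8$.

The first move changes $(F_2,F_3)$ by $(10,8)$. The second changes it by $(-6,6)$, and is always followed by the first. A single step changes $F_2$ and $F_3$ by at most $8$. So neither of them ever falls more than $24$ below its value at $w$. By \eqref{margin}, the path stays in $V$.

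Since the level is less than $9$, the path stays in $\partial V$. By \eqref{below}, it stays in $P$.

We have linked $u$ to an axis point, to an exceptional point, or to one of two terminal points for one of the three planes. The number of these points is bounded in terms of $\kappa$ alone. This proves III.\qed

\end{document}
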